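\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\U}{\mathbb{U}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\tp}{\mathrm{tp}}

\title{Ramsey expansions of $\omega$-stable $\omega$-categorical structures using simplicial groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

ABSTRACT. Every countable $\omega$-stable $\omega$-categorical structure is shown to be interpretable in the atomless Boolean algebra with its generic natural ordering. Such a structure therefore has an $\omega$-categorical Ramsey expansion, and its automorphism group has a metrizable universal minimal flow. This settles the superstable case of a question of Bodirsky, Pinsker and Tsankov, and of Melleray, Nguyen Van Th\'e and Tsankov, whose answer is negative for stable structures. The main tool is Wang's description of 1-analysable covers by simplicial groupoids. Two examples explain the roles of the Boolean operations and of the order.

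\tableofcontents

\section{Introduction}

Given a countable $\omega$-categorical structure $M$, one may try to add relations to it until it has the Ramsey property, while keeping it $\omega$-categorical. By \cite{KPT}, this amounts to finding a closed oligomorphic subgroup of $\Aut(M)$ which is extremely amenable. Whether this is always possible was asked in \cite{BPT} and \cite{MNT}. Evans, Hubi\v{c}ka and Ne\v{s}et\v{r}il showed in \cite{EHN} that it is not, and their argument applies to Hrushovski's stable $\omega$-categorical pseudoplane. Obstructions of another kind have recently been given in \cite{BHJN}.

The next class down in the stability hierarchy is that of superstable $\omega$-categorical structures. These are $\omega$-stable \cite{Lac74}, and are built from pure sets and from affine and projective spaces over finite fields \cite{CHL}. When only pure sets occur, Lachlan \cite{Lac87} proved that the structure is interpretable in $(\mathbb{Q},<)$, which provides a Ramsey expansion; see also \cite{BBM}. Ramsey theorems are known for the geometries themselves \cite{GLR}, and for finite abelian groups \cite{Voi}. Jahel and Zucker \cite{JZ} proved that an extension of two Polish groups with metrizable universal minimal flows again has one. This deals with finite covers. It does not deal with families of affine spaces, where the kernel has an infinite discrete quotient. As far as we know, the question has remained open for $\omega$-stable structures, and even for totally categorical ones.

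In this paper, we answer it positively, with a single Ramsey structure that serves in all cases: every countable $\omega$-stable $\omega$-categorical structure is interpretable in the ordered atomless Boolean algebra (Theorem \ref{main}). This is an analogue of Lachlan's theorem with no restriction on the geometries.

The method comes from Wang's paper \cite{Wan}, which builds on \cite{Hru12} and \cite{HM}. There, a cover whose fibers are internal but not independent is described by a \textit{simplicial groupoid}, made of one binding groupoid for each finite set of fibers. The cover is recovered from a commuting system of inclusions. Wang observes (Subsections 4.3 and 7.3) that a definable such system makes the cover interpretable in its base. Definable systems need not exist, and our task is to show that they do once the base is expanded. The new step is to realize the vector spaces of the base as spaces of locally constant functions on the Cantor space. The simplicial groupoid of a family of affine spaces then has a compact stalk at each point. A fixed point theorem applies in one well-chosen stalk, and the fixed point spreads to a continuous section.

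First, we recall the facts we need about strictly minimal sets. Then, in section 3, we prove the fixed point theorem. Section 4 lifts group actions through finite, modular and affine covers, and section 5 assembles these steps. Finally, two examples are computed in section 6.

\section{Ramsey expansions and strictly minimal sets}

\subsection{General definitions and context}

An action of a topological group on a countable set is \textit{continuous} if all stabilizers are open.

\begin{defi}
A topological group is \textit{extremely amenable} if each of its continuous actions on a nonempty compact Hausdorff space has a fixed point. A \textit{Ramsey expansion} of a countable structure is an expansion whose automorphism group is extremely amenable.
\end{defi}

We shall use the following results.

\begin{theo}\label{dynamics}
\begin{enumerate}
\item \textup{(\cite{KPT})} The automorphism group of the limit of a Fra\"iss\'e class of finite linearly ordered structures is extremely amenable if and only if the class has the Ramsey property.
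\item \textup{(\cite{BPT})} An open subgroup of an extremely amenable group is extremely amenable.
\item \textup{(\cite{Zuc}, see also \cite{MNT})} A countable $\omega$-categorical structure has an $\omega$-categorical Ramsey expansion if and only if the universal minimal flow of its automorphism group is metrizable. In that case, this flow has a comeagre orbit.
\item \textup{(\cite{AZ})} A countable structure $M$ is interpretable without parameters in a countable $\omega$-categorical structure $N$ if and only if $\Aut(N)$ has a continuous action on $M$, by automorphisms, with finitely many orbits.
\end{enumerate}
\end{theo}

Throughout sections 2 to 5, $M$ is a countably infinite $\omega$-stable $\omega$-categorical structure, and $G=\Aut(M)$. We work in $M^{eq}$, and treat finite tuples as elements. We write $G_C$ for the pointwise stabilizer of $C$. \textit{Invariant} means $G$-invariant unless another group is named. By $\omega$-categoricity, a $G_b$-invariant subset of a sort is $b$-definable, and a countable set with a continuous transitive action of $G$ can be identified with an orbit in $M^{eq}$.

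The next proposition is the usual stable embeddedness statement. We include the proof because our sets may meet infinitely many sorts.

\begin{prop}\label{embedded}
Let $Y\subseteq M^{eq}$ be $G_b$-invariant, for some finite tuple $b$ from $Y$.
\begin{enumerate}
\item The type over $Y$ of any element is implied by its restriction to a finite subset of $Y$.
\item Every elementary permutation of $Y$ extends to an automorphism of $M$. Two elements with the same type over $Y$ are conjugate under $G_Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Given $m$, pick a finite $C\subseteq Y$ containing $b$ such that $\tp(m/C)$ and $\tp(m/Y)$ have the same Morley rank and degree. If $m'\equiv_C m$, then $m'=gm$ for some $g\in G_C$. Since $g$ preserves $Y$, the type $\tp(m'/Y)$ also has this rank and degree, so it equals $\tp(m/Y)$. This proves 1.

The hypothesis on $Y$ is preserved when finitely many elements are added. Types over all these sets are therefore isolated, and 2 follows by back-and-forth.
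\end{proof}

In particular, an element fixed by $G_Y$ is definable over $Y$.

\subsection{Strictly minimal sets}

\begin{defi}
A set $D$ is \textit{strictly minimal over $b$} if it is $b$-definable and strongly minimal, $D\cap\acl(b)=\emptyset$, and $D\cap\acl(bx)=\{x\}$ for all $x\in D$. Its \textit{geometry} is given by algebraic closure over $b$.

Two strongly minimal sets are \textit{non-orthogonal} if, over some set containing their parameters, a non-algebraic point of one is interalgebraic with a point of the other. This is an equivalence relation.
\end{defi}

The following is the structure theory of Cherlin, Harrington and Lachlan, which includes the Cherlin--Zilber classification. See \cite{CHL}, or Chapter 2 of \cite{Pil}.

\begin{theo}\label{CHL}
\begin{enumerate}
\item Every element of $M^{eq}$ has finite Morley rank.
\item If $m\notin\acl(b)$, then some element of $\acl(bm)$ has rank $1$ over $b$.
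\item If $D$ is strictly minimal over $b$, then one of the following holds:
\begin{itemize}
\item $D$ is \textup{degenerate}, and $G_b$ induces $\Sym(D)$;
\item $D$ is a \textup{projective} space over a finite field, and $G_b$ induces a group between $\mathrm{PGL}$ and $\mathrm{P\Gamma L}$;
\item $D$ is an \textup{affine} space over a finite field, and $G_b$ induces a group between $\mathrm{AGL}$ and $\mathrm{A\Gamma L}$.
\end{itemize}
In the first two cases, $D$ is called \textup{modular}.
\item Let $D$, $D'$ be non-orthogonal modular strictly minimal sets over $b$, $b'$, and let $C$ be a finite set containing $b$ and $b'$. Then every point of $D\setminus\acl(C)$ is interalgebraic over $C$ with a point of $D'$.
\end{enumerate}
\end{theo}

If $D$ is affine, its vector space $V$ of translations is $b$-definable. The projective space $P(V)$ is strictly minimal over $b$, and non-orthogonal to $D$.

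\begin{rem}\label{exchange}
Let $D$ and $D_i$, $i\in I$, be strongly minimal sets defined over $C$. If $D$ has a point in $\acl(C\cup\bigcup_i D_i)\setminus\acl(C)$, then $D$ is non-orthogonal to some $D_i$. To see this, add points of the $D_i$ to $C$ one at a time, and apply exchange when the point becomes algebraic.
\end{rem}

Let $D$ be modular, and let $W$ be a finite closed subset of its geometry. If $D$ is degenerate, let $L(W)$ be the pointwise stabilizer of $W$ in $\Sym(D)$. If $D=P(V)$, we identify $W$ with a subspace of $V$, and let $L(W)$ be the image in $\mathrm{PGL}(V)$ of its pointwise stabilizer in $\mathrm{GL}(V)$. It is well known that $L(W)$ and $L(W')$ generate $L(W\cap W')$. This is weak elimination of imaginaries for pure sets and vector spaces.

\begin{lemma}\label{local}
Let $D$ be modular and strictly minimal over $b$. Let $C$ be a set containing $b$ such that $W=D\cap\acl(C)$ is finite. Then every element of $L(W)$, extended by the identity on $C$, is elementary. In particular, algebraic closure over $C$ induces on $D$ the localization of its geometry at $W$.
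\end{lemma}

\begin{proof}
We may assume that $C$ is finite. Let $\Delta$ be the group induced on $D$ by $G_C$. By Proposition \ref{embedded}, there is a finite closed $W'\subseteq D$ such that $\tp(C/bW')$ implies $\tp(C/bD)$. Then $L(W')\leq\Delta$.

The finite closed sets $W'$ with $L(W')\leq\Delta$ are closed under intersection, so there is a least one. It is $\Delta$-invariant and finite, hence contained in $W$. Thus $L(W)\leq\Delta$.

For the last statement, note that if $\overline{x}$ is a finite tuple from $D$, the stabilizer of $\overline{x}$ in $L(W)$ has no finite orbit outside the span of $W\cup\overline{x}$.
\end{proof}

Consequently, in Theorem \ref{CHL}(4), interalgebraicity over $C$ is an isomorphism between the localizations of $D$ and $D'$ at their $C$-algebraic points.

\section{The ordered Boolean algebra}

\subsection{A generic ultrafilter}

Let $I$ be a finite linear order. The \textit{natural order} on the Boolean algebra of subsets of $I$ is defined by setting $u<v$ if the first point where $u$ and $v$ differ belongs to $v$. Embeddings of naturally ordered algebras correspond contravariantly to \textit{rigid surjections}, that is, surjections $f:I'\to I$ such that $i\mapsto\min f^{-1}(i)$ is increasing.

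These algebras form a Fra\"iss\'e class \cite{KPT}. It has the Ramsey property, by the theorem of Graham and Rothschild \cite{GR}: for all $I$, $J$ and $r$, there is a finite linear order $N$ such that, for each $r$-colouring of the rigid surjections $N\to I$, there is a rigid surjection $g:N\to J$ for which the maps $fg$, with $f:J\to I$ a rigid surjection, all have the same colour.

Let $(B,<)$ be the Fra\"iss\'e limit, and $H=\Aut(B,<)$. The algebra $B$ is atomless, and $H$ is oligomorphic and extremely amenable. Every transitive continuous $H$-set is a quotient of an orbit of tuples from $B$. So a product of two continuous $H$-sets with finitely many orbits has finitely many orbits.

We let $X$ be the Stone space of $B$. If $E$ is a finite abelian group, $C(X,E)$ denotes the group of locally constant maps $X\to E$.

\begin{prop}\label{point}
There is a point $x_0\in X$ with the following properties.
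\begin{enumerate}
\item Its stabilizer $H_0\leq H$ is extremely amenable.
\item Its orbit $X_0=Hx_0$ is dense in $X$.
\item If $B_0\subseteq B$ is a finite subalgebra, and $y,y'\in X_0$ lie in the same atom of $B_0$, then some element of $H$ fixes $B_0$ pointwise and sends $y$ to $y'$.
\end{enumerate}
\end{prop}

\begin{proof}
Consider the class of finite naturally ordered Boolean algebras with a predicate for an ultrafilter. Its members correspond to pairs $(I,i)$ with $i\in I$, and its embeddings to rigid surjections that respect the marked points.

Given $N$, let $N^+$ be obtained by adding a new last point $*$. If $f:N\to I$ is a rigid surjection and $i\in I$, let $f^i$ be its extension that sends $*$ to $i$. This is a morphism $(N^+,*)\to(I,i)$.

Let $f_k:(J_k,j_k)\to(I,i)$ be morphisms, for $k=1,2$. Pick rigid surjections $g_k:N\to J_k$ with $f_1g_1=f_2g_2$. Then $f_1g_1^{j_1}=f_2g_2^{j_2}$. So the class has amalgamation, and it has joint embedding since all its members contain the two-element algebra.

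For the Ramsey property, let $(I,i)$, $(J,j)$ and $r$ be given, and take $N$ from the Graham--Rothschild theorem. Given a colouring of the morphisms $(N^+,*)\to(I,i)$, give each rigid surjection $f:N\to I$ the colour of $f^i$. Let $g:N\to J$ be provided by the theorem. For every morphism $f:(J,j)\to(I,i)$, we have $fg^j=(fg)^i$. So these composites all have the same colour.

A marked point can be lifted along any surjection. Hence the Fra\"iss\'e limit of our class, with the predicate forgotten, has the extension property that characterizes $(B,<)$. We may thus write this limit as $(B,<,x_0)$, and 1 follows from Theorem \ref{dynamics}(1).

A finite subalgebra of $B$ with any marked atom embeds in $(B,<,x_0)$. By homogeneity of $(B,<)$, this gives 2.

For 3, write $y=hx_0$ and $y'=h'x_0$. The map $h'^{-1}h$ restricts to an isomorphism $h^{-1}B_0\to h'^{-1}B_0$ between substructures of $(B,<,x_0)$. Extend this restriction to some $h_0\in H_0$. Then $h'h_0h^{-1}$ fixes $B_0$ pointwise, and sends $y$ to $y'$.
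\end{proof}

\subsection{Compact choices}

The two lemmas below are routine uses of extreme amenability. The second is closely related to the results of \cite{JZ}.

\begin{lemma}\label{choice}
Let $A$ be a countable continuous $H$-set, and $(Z_a)_{a\in A}$ be a family of nonempty compact Hausdorff spaces. Suppose that $H$ acts on their disjoint union, with $hZ_a=Z_{ha}$, and that each stabilizer $H_a$ acts continuously on $Z_a$. Then there are points $z_a\in Z_a$ with $hz_a=z_{ha}$ for all $h$ and $a$.
\end{lemma}

\begin{proof}
In each orbit, pick one $a$. By Theorem \ref{dynamics}(2), $H_a$ fixes some $z_a\in Z_a$. Translate this point along the orbit.
\end{proof}

\begin{lemma}\label{split}
Let $Z$ be a countable set, and $\Gamma$ be a closed subgroup of $\Sym(Z)$. Let $\theta:\Gamma\to H$ be a continuous surjective homomorphism whose kernel has finite orbits on $Z$. Then $\theta$ has a section which is a continuous homomorphism.
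\end{lemma}

\begin{proof}
The kernel $\Gamma_0$ is compact, and $\Gamma$ permutes its orbits. Let $Y$ be the compact space of all ways of choosing a linear order on each of these orbits. The group $\Gamma$ acts continuously on $Y$, and $\Gamma_0$ acts freely. By the open mapping theorem, $\Gamma/\Gamma_0\simeq H$ as topological groups. So $\Gamma$ fixes a point $\Gamma_0y$ of the compact Hausdorff space $Y/\Gamma_0$.

The stabilizer $\Gamma_y$ is closed, meets $\Gamma_0$ trivially, and satisfies $\Gamma_0\Gamma_y=\Gamma$. Thus $\theta$ restricts to a continuous bijective homomorphism $\Gamma_y\to H$ of Polish groups, whose inverse is continuous.
\end{proof}

\subsection{Coherent families in systems of torsors}

\begin{defi}\label{boolean}
Let $A$ be a countable continuous $H$-set. A \textit{Boolean system} over $A$ consists of the following data:
\begin{enumerate}
\item for each finite $c\subseteq A$, a finite abelian group $E_c$, and a torsor $Q_c$ under $C(X,E_c)$;
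\item for $c\subseteq d$, a homomorphism $E_d\to E_c$ and a map of torsors $Q_d\to Q_c$ over it, called \textit{restrictions}, which compose in the obvious way;
\item continuous actions of $H$ on $\bigsqcup_cE_c$ and $\bigsqcup_cQ_c$, commuting with restrictions, such that each $h$ induces isomorphisms $E_c\to E_{hc}$ and bijections $Q_c\to Q_{hc}$, and
\[
h(t+f)=ht+hf\qquad\text{for } t\in Q_c,\ f\in C(X,E_c),
\]
where $(hf)(x)=h(f(h^{-1}x))$.
\end{enumerate}
A family $(\kappa_c)_c$, with $\kappa_c\in Q_c$, is \textit{coherent} if it is compatible with restrictions. It is \textit{$H$-invariant} if $h\kappa_c=\kappa_{hc}$ for all $h$ and $c$.
\end{defi}

The space of coherent families is not compact in general, so extreme amenability of $H$ does not apply to it directly.

\begin{theo}\label{fixed}
Every Boolean system has an $H$-invariant coherent family.
\end{theo}

\begin{proof}
For $x\in X$, let the \textit{stalk} $Q_{c,x}$ be the quotient of $Q_c$ by the group of functions vanishing at $x$. It is a torsor under $E_c$, and so a finite nonempty set. Let $t_x$ denote the image in $Q_{c,x}$ of an element $t\in Q_c$. Restrictions pass to stalks, and each $h\in H$ induces bijections $Q_{c,x}\to Q_{hc,hx}$.

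Let $x_0$ be as in Proposition \ref{point}. The projective limit $\varprojlim_cQ_{c,x_0}$ is a nonempty compact space, on which $H_0$ acts continuously. Let $(z_c)_c$ be a fixed point. The formula
\[
z_{hc,hx_0}:=hz_c
\]
then defines, without ambiguity, elements $z_{c,y}\in Q_{c,y}$ for all $c$ and all $y\in X_0$. They are compatible with restrictions, and $hz_{c,y}=z_{hc,hy}$.

Fix $c$, and pick any $t\in Q_c$. For $y\in X_0$, write $z_{c,y}=t_y+f(y)$, with $f(y)\in E_c$. By continuity of the actions, there is a finite subalgebra $B_0$ whose pointwise stabilizer fixes $c$, $t$, and every element of $E_c$. For $h$ in this stabilizer, we get
\[
t_{hy}+f(hy)=z_{c,hy}=hz_{c,y}=t_{hy}+f(y).
\]
By Proposition \ref{point}(3), $f$ is therefore constant on the trace on $X_0$ of each atom of $B_0$. So it extends to an element of $C(X,E_c)$.

Set $\kappa_c=t+f$. Since $X_0$ is dense, $\kappa_c$ is the \textit{only} element of $Q_c$ whose image in $Q_{c,y}$ is $z_{c,y}$ for all $y\in X_0$. By this uniqueness, the family $(\kappa_c)_c$ is coherent and $H$-invariant.
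\end{proof}

\section{Lifting an action to a cover}

We shall make $H$ act on larger and larger parts of $M^{eq}$. The division into finite, modular and affine steps is the one familiar from \cite{CHL}, \cite{AZ} and \cite{Hru89}.

If $\U\subseteq M^{eq}$ is invariant, let $\Aut(\U)$ be its group of elementary permutations. It is closed in $\Sym(\U)$, and the restriction map $G\to\Aut(\U)$ is onto by Proposition \ref{embedded}.

\begin{defi}
An \textit{admissible action} on an invariant set $\U$ is a continuous homomorphism $\rho:H\to\Aut(\U)$ such that each $G$-orbit in $\U$ is a finite union of $H$-orbits. For $a\in\U$, we often write $ha$ for $\rho(h)(a)$.
\end{defi}

The \textit{standard geometries} are the pure set $B$, and the projective spaces $P(C(X,\F_q))$. The group $H$ acts continuously on each of them, with finitely many orbits. In the projective case, it acts by linear maps.

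\begin{defi}\label{base}
A \textit{base} is an algebraically closed invariant set $\U$, with an admissible action $\rho$, an invariant set $J\subseteq\U$, and a family $(D_j,\varphi_j)_{j\in J}$, such that:
\begin{enumerate}
\item $D_j\subseteq\U$ is modular and strictly minimal over $j$, and $gD_j=D_{gj}$ for all $g\in G$. The $D_j$ are pairwise orthogonal.
\item $\varphi_j$ is an isomorphism from the geometry $D_j$ onto a standard geometry, and $\varphi_{hj}\circ\rho(h)=h\circ\varphi_j$ for all $h\in H$.
\item If a strongly minimal set is defined over a finite set $C$, and has a point in $\acl(C\cup\U)\setminus\acl(C)$, then it is non-orthogonal to some $D_j$.
\end{enumerate}
A base \textit{extends} another if it extends all these data.
\end{defi}

For instance, $\acl(\emptyset)$ is a base, with the trivial action and $J=\emptyset$.

\begin{rem}\label{complete}
Let $\U$ be a base, and $\U'=\acl(\U\cup\bigcup_aZ_a)$, where the $Z_a$ are strongly minimal sets defined over $\U$. Suppose that a strongly minimal set $Y$, defined over a finite set $C$, has a point $y\in\acl(C\cup\U')\setminus\acl(C)$. If $y\in\acl(C\cup\U)$, then $Y$ is non-orthogonal to some $D_j$. Otherwise, it is non-orthogonal to some $Z_a$, by Remark \ref{exchange}. This is how condition 3 will be preserved.
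\end{rem}

\subsection{Finite covers}

\begin{prop}\label{finite}
An admissible action on an invariant set $\U$ extends to an admissible action on $\acl(\U)$.
\end{prop}

\begin{proof}
Let $\Gamma$ be the group of pairs $(h,g)\in H\times\Aut(\acl(\U))$ such that $g$ extends $\rho(h)$. It is a closed group of permutations of $B\sqcup\acl(\U)$. It projects onto $H$, and the kernel has finite orbits. By Lemma \ref{split}, $\rho$ extends to a continuous action on $\acl(\U)$ by elementary maps.

Let $e\in\acl(u_1,\dots,u_n)$, with $u_i\in\U$. The $G$-orbit $O$ of $(e,u_1,\dots,u_n)$ has an $H$-equivariant finite-to-one map to the product of the $G$-orbits of the $u_i$. So $H$ has finitely many orbits on $O$, and hence on the $G$-orbit of $e$.
\end{proof}

\subsection{Modular covers}

\begin{prop}\label{modular}
Let $\U$ be a base, and $D$ be a modular strictly minimal set over some $b\in\U$. Then some base extending $\U$ contains $D$.
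\end{prop}

\begin{proof}
Since $G_b$ is transitive on $D$ and preserves $\U$, we may assume that $D\cap\U=\emptyset$.

First, we replace the conjugates of $D$ with a pairwise orthogonal family. Let $O$ be the orbit of $b$, and $D^{b'}$ be the conjugate of $D$ over $b'\in O$. By Lemma \ref{local}, the geometry of $D^{b'}$ over $\U$ is the same as over $b'$. So, if $D^{b'}$ and $D^{b''}$ are non-orthogonal, Theorem \ref{CHL}(4) shows that interalgebraicity over $\U$ is a bijection between them.

Let $J'\subseteq\U$ be the quotient of $O$ by non-orthogonality. For $j\in J'$, let $D_j$ be the set of pairs $(b',x)$, with $b'\in j$ and $x\in D^{b'}$, modulo interalgebraicity of the second coordinates over $\U$. This set is $j$-definable and disjoint from $\U$. For each $b'\in j$, it is in $b'$-definable bijection with $D^{b'}$. If $\overline{x}$ is a finite tuple from $D_j$, the finite set $D_j\cap\acl(\U\overline{x})$ is $G_{j\overline{x}}$-invariant, so it equals $D_j\cap\acl(j\overline{x})$. Hence $D_j$ is strictly minimal over $j$, with the same geometry as $D$.

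The new sets $D_j$ are pairwise orthogonal. They are also orthogonal to the old ones, since otherwise Theorem \ref{CHL}(4) would give them a point in $\U$.

Let $D^*$ be the standard geometry isomorphic to $D$. Let $\Lambda$ be $\Sym(D^*)$ in the degenerate case, and $\mathrm{PGL}(D^*)$ in the projective case. Define $\Lambda_j\leq\Sym(D_j)$ likewise. By Remark \ref{exchange}, $D_j$ has no point algebraic over $\U$ and the other $D_k$, $k\in J'$. So Lemma \ref{local} gives:
\begin{equation}\label{product}
\text{every element of }\prod_{j\in J'}\Lambda_j\text{, extended by the identity on }\U\text{, is elementary.}
\end{equation}

Let $\Psi_j$ be the set of isomorphisms of geometries $D_j\to D^*$, modulo composition with $\Lambda$. It is a singleton in the degenerate case. In the projective case, it is in bijection with $\Aut(\F_q)$, by the fundamental theorem of projective geometry. The group $G$ acts continuously on $\bigsqcup_j\Psi_j$, so we may view the elements of $\Psi_j$ as imaginaries algebraic over $j$, and thus as elements of $\U$. By Lemma \ref{choice}, pick $H$-equivariantly one class in each $\Psi_j$, and let $\varphi_j$ be a representative. Then
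\[
\varphi_{hj}\circ g\circ\varphi_j^{-1}\in\Lambda\qquad\text{whenever } g\in G \text{ extends }\rho(h).
\]

Let $h$ act from $D_j$ to $D_{hj}$ by $\varphi_{hj}^{-1}\circ h\circ\varphi_j$. Since $H$ acts on $D^*$ by elements of $\Lambda$, this map differs from $g$ by an element of $\Lambda_j$. By (\ref{product}), we have extended $\rho(h)$ to an elementary permutation of $\U\cup\bigcup_{j\in J'}D_j$. As an $H$-set, $\bigcup_{j\in J'}D_j$ is $J'\times D^*$, so the action is admissible.

Extend the action to the algebraic closure by Proposition \ref{finite}, and add the pairs $(D_j,\varphi_j)$, $j\in J'$, to the family. By Remark \ref{complete}, we get a base, and it contains $D$.
\end{proof}

\subsection{The simplicial groupoid of an affine cover}

For the rest of this section, $\U$ is a base, and $S_b$ is an affine strictly minimal set over some $b\in\U$. We assume that $S_b$ is disjoint from $\U$, and that its vector space of translations $V_b$ is contained in $\U$.

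Let $A$ be the orbit of $b$, and let $S_a$, $V_a$, for $a\in A$, be the conjugates of $S_b$, $V_b$. Replacing $S_a$ with $\{a\}\times S_a$, we assume the $S_a$ pairwise disjoint, and we let $S$ be their union. Then $S\to A$ is a 1-analysable cover of $\U$, whose fibers are not independent in general. We now describe its binding simplicial groupoid, in the sense of \cite{Wan}, and prove the one property of it that we need.

Let $K=G_{\U}$, a normal subgroup of $G$. It fixes $V_a$ pointwise, so it acts on $S_a$ by translations.

\begin{defi}
Let $c\subseteq A$ be finite. Set $S_c=\prod_{a\in c}S_a$ and $V_c=\prod_{a\in c}V_a$. The \textit{binding group} $K_c\leq V_c$ is the group of translations of $S_c$ induced by $K$. The set of \textit{objects} over $c$ is $Q_c=S_c/K_c$. A \textit{morphism} from $\kappa$ to $\kappa'$ is an element $v\in V_c$ such that $\kappa+v=\kappa'$.
\end{defi}

This defines a connected groupoid over each $c$, with automorphism groups $K_c$. For $c\subseteq d$, projection gives a surjection $K_d\to K_c$, and a restriction map $Q_d\to Q_c$. Coherent families are defined as in Definition \ref{boolean}. They correspond to the commuting systems of inclusions of \cite{Wan} in which the inclusions are the obvious ones.

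Since $K$ is normal, $gK_c=K_{gc}$ for all $g\in G$. So the elements of $Q_c$ are imaginaries. They are fixed by $K$, and hence belong to $\U$. In particular, $H$ acts on $\bigsqcup_cQ_c$ through $\rho$.

\begin{prop}\label{criterion}
If the system $(Q_c)_c$ has an $H$-invariant coherent family, then $\rho$ extends to an admissible action on $\U\cup S$.
\end{prop}

\begin{proof}
Let $(\kappa_c)_c$ be such a family. For $c\subseteq d$, the $K$-orbit $\kappa_d$ projects \textit{onto} the $K$-orbit $\kappa_c$. Since $A$ is countable, we can inductively pick points $s_a\in S_a$ such that $s_c:=(s_a)_{a\in c}\in\kappa_c$ for all finite $c$. Define
\[
\rho(h)(s_a+v)=s_{ha}+\rho(h)v\qquad\text{for }v\in V_a.
\]
This makes $S$ an $H$-set isomorphic to $\bigsqcup_aV_a$, so the action is continuous with finitely many orbits.

It remains to see that $\rho(h)$ is elementary. Let $c$ be finite, and let $g\in G$ agree with $\rho(h)$ on $\U$. Both $gs_c$ and $s_{hc}$ lie in the $K$-orbit $\kappa_{hc}$. After composing $g$ with an element of $K$, we may thus assume that $gs_a=s_{ha}$ for all $a\in c$. Then $g$ agrees with $\rho(h)$ on $\U\cup\bigcup_{a\in c}S_a$.
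\end{proof}

\subsection{Computing the binding groups}

Let $q$ be the size of the field of scalars of $V_b$, let $p$ be its characteristic, and set $\V=C(X,\F_q)$.

By conditions 1 and 3 of Definition \ref{base}, $P(V_a)$ is non-orthogonal to $D_j$ for exactly one $j=j(a)$, which is thus definable over $a$. By Theorem \ref{CHL}(4) and Lemma \ref{local}, interalgebraicity over $a$ identifies $P(V_a)$ with the localization of $D_{j(a)}$ at $D_{j(a)}\cap\acl(a)$. In particular, $\varphi_{j(a)}$ takes its values in $P(\V)$. Let $W_a\leq\V$ be the finite subspace that corresponds to $D_{j(a)}\cap\acl(a)$. We have $hW_a=W_{ha}$ for $h\in H$, and we have obtained a collineation $P(\V/W_a)\to P(V_a)$.

\begin{lemma}\label{coordinates}
There are additive maps $\pi_a:\V\to V_a$ and $r_a:\V\to W_a$, for $a\in A$, such that:
\begin{enumerate}
\item $\pi_a$ is semilinear and onto, has kernel $W_a$, and induces the collineation above;
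\item $r_a$ is the identity on $W_a$;
\item $\rho(h)\circ\pi_a=\pi_{ha}\circ h$ and $h\circ r_a=r_{ha}\circ h$, for all $h\in H$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the fundamental theorem of projective geometry, exactly $q-1$ maps satisfy 1, and they differ by scalars. The map $\rho(h)$ is elementary, and the $\varphi_j$ are equivariant. So $\pi\mapsto\rho(h)\pi h^{-1}$ sends the maps for $a$ to the maps for $ha$. The action of $H_a$ on these $q-1$ maps is continuous, since they are distinguished by their values at one vector.

The additive maps satisfying 2 form a nonempty closed subset of the compact space $W_a^{\V}$, on which $H_a$ acts continuously. Now apply Lemma \ref{choice} to both families.
\end{proof}

Let $\widetilde K_c\leq\V^c=C(X,\F_q^c)$ be the preimage of $K_c$ under $\prod_{a\in c}\pi_a$. For $v\in\V$ and $\lambda\in\F_q^c$, write $v\otimes\lambda=(\lambda_av)_{a\in c}$. Define
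\[
k_c=\{\lambda\in\F_q^c \mid v\otimes\lambda\in\widetilde K_c\text{ for all }v\in\V\}.
\]
This is a subspace of $\F_q^c$, and $C(X,k_c)\leq\widetilde K_c$. For $c\subseteq d$, projection maps $k_d$ into $k_c$. For $h\in H$, the bijection $c\to hc$ carries $k_c$ to $k_{hc}$, by Lemma \ref{coordinates}(3).

\begin{prop}\label{binding}
The group $C(X,k_c)$ has finite index in $\widetilde K_c$.
\end{prop}

\begin{proof}
For $j\in j(c)$, let $c_j=\{a\in c\mid j(a)=j\}$. Let $W^j\leq\V$ be the finite subspace that corresponds to $D_j\cap\acl(c)$. It contains $W_a$ for all $a\in c_j$.

Fix $j$. Let $\xi:\V\to\F_q$ be a linear form vanishing on $W^j$, let $v\in\ker\xi$, and consider the transvection $\ell(u)=u+\xi(u)v$. We claim that $\widetilde K_c$ is preserved by the map that acts as $\ell$ on the coordinates in $c_j$, and trivially on the others.

By Remark \ref{exchange}, adding the sets $D_k$, for $k\in j(c)\setminus\{j\}$, to $c$ makes no new point of $D_j$ algebraic. So, by Lemma \ref{local} and Proposition \ref{embedded}, some $g\in G_c$ induces $\ell$ on $D_j$, and fixes these $D_k$ pointwise. Identify $V_a$ with $\V/W_a$ using $\pi_a$. Then $g$ acts semilinearly on $\V/W_a$. It induces the same collineation as $\ell$ if $a\in c_j$, and the trivial one if $a\in c\setminus c_j$. So it acts as $\mu_a\ell$, respectively as $\mu_a$, for some $\mu_a\in\F_q^\times$. Since $\mu_a^{q-1}=1$ and $\ell^p=1$, the element $g^{1-q}$ acts as $\ell$, respectively as the identity. This element preserves $K_c$, which proves the claim.

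Now let $z\in\widetilde K_c$, and let $Z\leq\V$ be spanned by $W^j$ and the $z_a$, for $a\in c_j$. Let $\xi$ be a linear form on $Z$ vanishing on $W^j$. Define $\lambda(\xi)\in\F_q^c$ to be $\xi(z_a)$ at $a\in c_j$, and $0$ elsewhere. For each $v\in\V\setminus Z$, we can extend $\xi$ to $\V$ so that $\xi(v)=0$. Applying the claim to $z$, and subtracting $z$, we get $v\otimes\lambda(\xi)\in\widetilde K_c$. The vectors outside $Z$ generate the additive group of $\V$, so $\lambda(\xi)\in k_c$.

Let $e_1,\dots,e_n$ be a basis of a complement of $W^j$ in $Z$, and $\xi_1,\dots,\xi_n$ be the dual forms vanishing on $W^j$. Subtracting the element $\sum_ie_i\otimes\lambda(\xi_i)$ of $C(X,k_c)$ from $z$ moves all the coordinates in $c_j$ into $W^j$, and leaves the others unchanged. Doing this for each $j$, we see that $z$ is congruent, modulo $C(X,k_c)$, to an element of the finite group $\prod_j(W^j)^{c_j}$.
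\end{proof}

\subsection{Constructing an invariant coherent family}

\begin{theo}\label{affine}
Some base extending $\U$ contains $S$.
\end{theo}

\begin{proof}
We shall find a Boolean system that maps to $(Q_c)_c$ with finite fibers.

The map $(\pi_a,r_a):\V\to V_a\times W_a$ is an isomorphism of groups. It makes $\widetilde S_a:=S_a\times W_a$ a torsor under $\V$. Set
\[
E_c=\F_q^c/k_c,\qquad \widetilde Q_c=\Big(\prod_{a\in c}\widetilde S_a\Big)\Big/C(X,k_c).
\]
Then $\widetilde Q_c$ is a torsor under $C(X,E_c)$, and projections give restriction maps. The group $H$ acts continuously on $\bigsqcup_cE_c$ by permuting coordinates. Forgetting the factors $W_a$ gives maps $\widetilde Q_c\to Q_c$ that commute with restrictions. Their fibers are the orbits of $\widetilde K_c/C(X,k_c)$, so they are finite by Proposition \ref{binding}.

We still need an action of $H$ on the $\widetilde Q_c$. Let $\Gamma$ be the group of pairs $(h,\gamma)$, where $h\in H$ and $\gamma$ is a permutation of $\bigsqcup_c\widetilde Q_c$, such that:
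\begin{itemize}
\item $\gamma$ maps $\widetilde Q_c$ to $\widetilde Q_{hc}$, and commutes with restrictions;
\item $\gamma(t+f)=\gamma(t)+hf$, for all $t\in\widetilde Q_c$ and $f\in C(X,E_c)$;
\item $\gamma$ induces $\rho(h)$ on $\bigsqcup_cQ_c$.
\end{itemize}
This is a closed group of permutations of $B\sqcup\bigsqcup_c\widetilde Q_c$. The kernel of $\Gamma\to H$ has finite orbits, by the third condition.

Moreover, $\Gamma\to H$ is onto. Indeed, given $h$, let $g\in G$ extend $\rho(h)$. By Lemma \ref{coordinates}(3), the maps $\widetilde S_a\to\widetilde S_{ha}$ given by $(s,w)\mapsto(gs,hw)$ are maps of torsors over $h:\V\to\V$. They induce a permutation $\gamma$ with the three properties above.

By Lemma \ref{split}, $\Gamma\to H$ has a continuous homomorphic section. This makes $(E_c,\widetilde Q_c)_c$ a Boolean system, and the maps $\widetilde Q_c\to Q_c$ equivariant. Theorem \ref{fixed} gives an $H$-invariant coherent family in $(\widetilde Q_c)_c$, and its image is one in $(Q_c)_c$.

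By Propositions \ref{criterion} and \ref{finite}, $\rho$ extends to an admissible action on $\acl(\U\cup S)$. We keep the same family $(D_j,\varphi_j)_{j\in J}$. Each $S_a$ is non-orthogonal to $D_{j(a)}$, so Remark \ref{complete} shows that we have a base.
\end{proof}

\section{The interpretation}

\begin{theo}\label{main}
Every countable $\omega$-stable $\omega$-categorical structure $M$ is interpretable, without parameters, in $(B,<)$.
\end{theo}

\begin{proof}
Let $m_1,\dots,m_n$ represent the orbits of $G$ on $M$. Among all bases, pick one, $\U$, that minimizes the sum of the Morley ranks of the types $\tp(m_i/\U)$. This sum is finite by Theorem \ref{CHL}(1). We claim that $M\subseteq\U$.

Otherwise, some $m=m_i$ is not in $\U$. Pick $b\in\U$ such that $m$ is independent from $\U$ over $b$. By Theorem \ref{CHL}(2), some $e\in\acl(bm)$ has rank $1$ over $b$. By independence, $e\notin\U$. Enlarging $b$ within $\acl(b)$, we may assume that $\tp(e/b)$ has degree $1$. Its set of realizations is then strongly minimal. Passing to the quotient by interalgebraicity over $b$, we may assume that $e$ lies in a set $D$ which is strictly minimal over $b$.

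If $D$ is modular, Proposition \ref{modular} gives a base $\U'$ that extends $\U$ and contains $D$.

If $D$ is affine, with vector space of translations $V$, we first apply Proposition \ref{modular} to $P(V)$. The resulting base is algebraically closed, so it contains $V$. By transitivity of $G_b$ on $D$, it either contains $D$ or is disjoint from it. In the second case, we apply Theorem \ref{affine}. Again, we get a base $\U'$ that extends $\U$ and contains $D$.

Now, $e\in\U'$ is algebraic over $\U m$, but not over $\U$. So $m$ forks with $\U'$ over $\U$, and its Morley rank drops. This contradicts the choice of $\U$.

Thus $H$ acts continuously on $M$, by automorphisms, with finitely many orbits. We conclude by Theorem \ref{dynamics}(4).
\end{proof}

\begin{coro}
Let $M$ be a countable superstable $\omega$-categorical structure, for instance a countable model of a totally categorical theory. Then $M$ has an $\omega$-categorical Ramsey expansion. The universal minimal flow of $\Aut(M)$ is metrizable, and has a comeagre orbit.
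\end{coro}

\begin{proof}
By \cite{Lac74}, $M$ is $\omega$-stable. Consider the action of $H$ on $M$ given by the theorem, which has finitely many orbits on each power of $M$. The expansion of $M$ by all $H$-invariant relations is thus $\omega$-categorical. The image of $H$ is dense in its automorphism group, which is therefore extremely amenable. The rest is Theorem \ref{dynamics}(3).
\end{proof}

\begin{rem}
By \cite{EHN}, ``superstable'' cannot be replaced with ``stable'' in this corollary.
\end{rem}

\section{Computations}

We end with two examples. The first shows why we add Boolean operations to the base, and the second why we add an order.

\subsection{Example: the free $\mathbb{Z}/4\mathbb{Z}$-module}

Let $M$ be the free $\mathbb{Z}/4\mathbb{Z}$-module of countably infinite rank. Let $V=M/2M$, which we identify with $2M$ using multiplication by $2$. Then $M\to V$ is a family of torsors under $V$, whose simplicial groupoid is studied in Subsection 6.1 of \cite{Wan}.

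A coherent family of objects comes from a set-theoretic section $s:V\to M$. For each line $L=\{u,v,u+v\}$ of $P(V)$, the object over $L$ determines the vector
\[
t_L=s(u)+s(v)+s(u+v)\in V.
\]

\begin{prop}
There is no section $s$ such that $t_L$ lies in the span of $L$ for every line $L$.
\end{prop}

\begin{proof}
Fix a basis of $M$. Write $s(v)=\widehat v+2f(v)$, where $\widehat v$ is the lift of $v$ with coordinates in $\{0,1\}$, and $f(v)\in V$. Let $\sigma_L\in V$ be the indicator vector of the union of the supports of the points of $L$. A coordinatewise computation gives
\[
t_L=\sigma_L+\sum_{w\in L}f(w).
\]
Consider the seven lines of the plane spanned by the first three basis vectors. For each of them, let $\xi_L$ be the nonzero linear form in $x_1,x_2,x_3$ that vanishes on $L$. The three lines through a point have forms that add up to $0$. Hence
\[
\sum_L\xi_L(t_L)=\sum_L\xi_L(\sigma_L).
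\]
The term $\xi_L(\sigma_L)$ is $0$ when $\xi_L$ is $x_i$ or $x_i+x_j$, and it is $1$ when $\xi_L=x_1+x_2+x_3$. So $\xi_L(t_L)\neq0$ for some $L$.
\end{proof}

If a coherent family is invariant under the automorphisms of some $\omega$-categorical expansion of $V$, then $t_L$ is definable over $L$ in that expansion. Such an expansion must therefore create algebraicity beyond linear span. The Boolean algebra does so. Indeed, with $M=C(X,\mathbb{Z}/4\mathbb{Z})$ and $V=B$, we can let $s(v)$ be the indicator function of $v$, and then $t_L=u\vee v$.

\subsection{Example: a four-fold cover of pairs}

Let $D$ be a countably infinite set. For each pair $\{u,v\}\subseteq D$, add a directed cycle of length four, together with a map that sends its vertices alternately to $u$ and $v$. The resulting structure $M$ is a finite cover of the set of pairs, of the kind surveyed in \cite{EMI}. It is $\omega$-stable and $\omega$-categorical.

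\begin{prop}
The structure $M$ is not interpretable without parameters in the unordered algebra $B$.
\end{prop}

\begin{proof}
Otherwise, $\Aut(B)$ would act on $M$ by automorphisms, with finitely many orbits, and hence non-trivially on $D$. The group $\Aut(B)$ is simple \cite{And}, so it is generated by its involutions. Some involution would thus exchange two points $u$ and $v$ of $D$. But an automorphism that exchanges $u$ and $v$ rotates the cycle over $\{u,v\}$ by an odd number of steps, so it has order $4$ on that cycle.
\end{proof}

\end{document}
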